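# Exact dilute limit of the atom-molecule theory of a Bose gas near a Feshbach resonance

Claude

*Autonomous unpublished manuscript*

**Abstract.** Near a Feshbach resonance, pairs of condensed atoms are coherently converted into molecules. Starting from the bare atom-molecule hamiltonian, we determine the evolution of both condensates in the dilute limit, through first order in the gas parameter $\sqrt{na^3}$ and for any smooth time-dependent detuning. No diagrams are selected and no correlations are discarded. At leading order we prove the coupled Gross-Pitaevskii equations with ladder-dressed couplings, and we show that the depletion stays bounded. At the next order we recover the nonlocal molecular self energy of Duine and Stoof, together with all other terms of the same size. We also prove that these additional terms do not in general cancel.

## 1. Introduction

Atom-molecule coherence has been observed in Bose-Einstein condensates near both broad [1] and narrow [2] Feshbach resonances. Its simplest description is a pair of coupled Gross-Pitaevskii equations [3,4]. Duine and Stoof [5] derived such equations from a microscopic hamiltonian by summing ladder diagrams, and found an additional molecular self energy proportional to $\sqrt{i\partial_t}$. They later refined this term by including Hartree-Fock shifts and background scattering [6,7]. Other treatments use the Hartree-Fock-Bogoliubov approximation [8–10] or a cumulant expansion [11]. All of these rest on a truncation whose error is not controlled. A derivation that decides which terms are correct has to meet three conditions.

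First, it must compare the effective equations with the exact many-body evolution in a definite limit. We use the Gross-Pitaevskii limit, in which the number of atoms is of order $N$ and the range of the interactions is $1/N$ times the size of the cloud. All ladder diagrams then contribute at leading order. Second, it must allow the detuning to depend on time, as it does in experiments.

Third, it must go beyond leading order. The square-root term is a correction of relative size $1/N$, which is much smaller than the relative fluctuations $N^{-1/2}$ of the fields. Neither a proof of condensation nor a Bogoliubov approximation of the state is accurate enough to detect it.

For a gas without molecules, the Gross-Pitaevskii equation was derived in [12–15]. A norm approximation of the state was obtained in [16], and moment bounds for the fluctuations were studied in [17]. Expansions in $1/N$ are known for weak, long-range interactions [18]. We know of no corresponding result for the atom-molecule hamiltonian, even at leading order. Its conversion term has no definite sign, and it makes the short-distance correlations of the atoms depend on the molecular condensate.

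We borrow three ideas. Expanding around a coherent state with built-in pair correlations goes back to Benedikter, de Oliveira and Schlein [14]. Correcting the number and energy operators by pair terms follows Brennecke and Kroschinsky [19]. Gaining regularity from two time derivatives of a quadratic form is the idea behind a theorem of Kisyński [20]. All many-body estimates that we need are proved below.

In section 2 we define the model, and in section 3 we extract the ladder sums from it by exact identities. In section 4 we bound the remaining fluctuations, and in section 5 we compute their limit. The main result, equations (39) and (40), is stated in section 6 and compared there with [5]. Section 7 contains our conclusions.

## 2. Bare atom-molecule theory

We set $\hbar=2m=1$, with $m$ the atomic mass. The Bose operators $a_x$ and $b_x$ annihilate an atom and a molecule at $x\in\mathbb R^3$, and $a(f)=\int\bar f(x)a_x\,dx$. Double integrals run over $x$ and $y$, with $r=x-y$ and $X=(x+y)/2$. For operators we write $\mathrm{Re}\,O=(O+O^*)/2$ and $\mathrm{Im}\,O=(O-O^*)/2i$. The kinetic energy and the number operators are
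$$K=\int\big(\nabla a_x^*\nabla a_x+\tfrac12\nabla b_x^*\nabla b_x\big),\qquad \mathcal N_{\rm m}=\int b_x^*b_x,\qquad \mathcal N=\int a_x^*a_x+2\mathcal N_{\rm m}.$$
We study the bare hamiltonian of [5], with a source that loads the gas:
$$\begin{aligned}H_N(t)={}&K+(\delta(t)+\nu)\mathcal N_{\rm m}+\frac1{2N}\iint v_N(r)\,a_x^*a_y^*a_ya_x\\&+\frac1{\sqrt N}\iint w_N(r)\,\big(b_X^*a_xa_y+{\rm h.c.}\big)+\sqrt N\,\big(a^*(\eta_{\rm a})+b^*(\eta_{\rm m})+{\rm h.c.}\big).\end{aligned}\tag{1}$$
Here $v_N(r)=N^3V(Nr)$ and $w_N(r)=N^3W(Nr)$. The functions $V\ge0$ and $W$ are real, radial, smooth and compactly supported. Neither needs to be small, and $W$ may change sign. The detuning $\delta(t)$ is any smooth real function. The constant $\nu$, fixed in (4), sets its origin.

The sources $\eta_{\rm a},\eta_{\rm m}$ lie in $C^\infty(\mathbb R;H^\infty)$, where $H^\infty$ is the intersection of all Sobolev spaces $H^s(\mathbb R^3)$. For $t\le0$ they vanish and the state $\Psi(t)$ is the vacuum $|0\rangle$. The gas thus builds up its own correlations, and we assume nothing about them. We fix a final time $t_{\rm f}$. Constants $C,c>0$ are independent of $t\le t_{\rm f}$ and of $N$, which is taken large.

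The density is of order $N$ and the scattering length is of order $1/N$. Hence $1/N$ is proportional to the gas parameter $\sqrt{na^3}$.

We need one crude bound. For all $\beta\ge0$ and integers $j,l\ge0$,
$$\|e^{\beta\mathcal N}K^l\partial_t^j\Psi\|\le e^{CN}.\tag{2}$$
Without sources, $H_N$ conserves $\mathcal N$ and is a bounded perturbation of $K$ on each eigenspace of $\mathcal N$. We can therefore construct $\Psi$ as a Dyson series in the sources. Its $n$th term has $\mathcal N\le2n$ and norm at most $(C\sqrt N)^n/\sqrt{n!}$. A time derivative amounts to translating $\delta$ and $\eta$ in time, and costs a factor of order $n$. This proves (2) for $l=0$.

For $l>0$ we use $K\Psi=i\partial_t\Psi-(H_N-K)\Psi$ and induction. The operator $H_N-K$ changes $\mathcal N$ by at most two and preserves every Sobolev space, with norms polynomial in $N$ and $\mathcal N$. The bound (2) justifies all commutators and time derivatives taken below.

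## 3. Ladder summations

Let $\omega$ and $h$ be the decaying solutions of
$$(-\Delta+\tfrac12V)\,\omega=\tfrac12V,\qquad(-\Delta+\tfrac12V)\,h=W.\tag{3}$$
They sum the ladder diagrams at zero energy. The background scattering length, the dressed coupling and the shift of the resonance are defined by
$$8\pi\mathfrak a=\int V(1-\omega),\qquad g=\int W(1-\omega)=\int\big(W-\tfrac12Vh\big),\qquad\nu=\int Wh.\tag{4}$$
The two expressions for $g$ agree because $-\Delta+V/2$ is symmetric. Outside the supports of $V$ and $W$ we have $\omega=\mathfrak a/|r|$ and $h=g/4\pi|r|$. The scattering length of two atoms is $(\mathfrak a-g^2/4\pi\delta)/N$, which has the usual resonant form.

The candidate mean-field equations are
$$\begin{aligned}i\partial_t\varphi&=-\Delta\varphi+\Pi\bar\varphi+\eta_{\rm a},\qquad\Pi=8\pi\mathfrak a\varphi^2+2g\psi,\\ i\partial_t\psi&=(-\tfrac12\Delta+\delta)\psi+g\varphi^2+\eta_{\rm m},\end{aligned}\tag{5}$$
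with $\varphi=\psi=0$ for $t\le0$. We call $\Pi$ the pairing field. The cubic term is repulsive and energy subcritical, and the quadratic terms are mass subcritical. The standard mass and energy estimates [21] therefore give a unique solution in $C^\infty(\mathbb R;H^\infty)$.

The sources can prepare any profiles in $H^\infty$ at a time $t_1>0$ and be switched off afterwards. To see this, multiply the source-free solution through these profiles by a smooth step in time, and read off $\eta$ from (5).

We now describe the short-distance correlations. Let $0\le\chi\le1$ be a smooth radial cutoff, equal to one for $|r|\le\ell$ and to zero for $|r|\ge2\ell$. For $\theta_1,\theta_2\in C^\infty(\mathbb R;H^\infty)$ we put
$$\kappa[\theta_1,\theta_2]=N\chi(r)\big[\omega(Nr)\theta_1(X)+h(Nr)\theta_2(X)\big],\qquad\vartheta=8\pi\mathfrak a\theta_1+2g\theta_2.\tag{6}$$
The two-atom hamiltonian is $\mathsf T=-\Delta_x-\Delta_y+v_N/N$, where $\Delta_x+\Delta_y=2\Delta_r+\Delta_X/2$. By (3),
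$$\begin{aligned}\mathsf T\kappa&=v_N\theta_1(X)+2w_N\theta_2(X)+\tau,\\ \tau&=-\tfrac12\Delta_X\kappa-2(\Delta\chi+2\nabla\chi\cdot\nabla_r)\frac{\vartheta(X)}{8\pi|r|}.\end{aligned}\tag{7}$$

We write $j_x=j(x,\cdot)$. A kernel $j$ is called *admissible* if $\|j\|_2+\sup_x\|j_x\|_2$ is bounded uniformly in $N$, and the same holds for each of its time derivatives. Since $N|\omega(Nr)|+N|h(Nr)|\le C/|r|$, both $\kappa$ and $\tau$ are admissible. They converge in $L^2(\mathbb R^6)$, together with their time derivatives, to limits that satisfy
$$\kappa_\infty=\frac{\chi(r)\vartheta(X)}{8\pi|r|},\qquad(-\Delta_x-\Delta_y)\kappa_\infty=\vartheta(X)\,\delta^3(r)+\tau_\infty.\tag{8}$$
Moreover $|\nabla_x\kappa|\le C/|r|^2$, so $\nabla_x\kappa$ is the kernel of a uniformly bounded operator by the Schur test.

For the condensates we define
$$\begin{aligned}k&=-\kappa[\varphi^2,\psi],&s&=v_N\varphi(x)\varphi(y)+2w_N\psi(X),\\ \rho&=\mathsf Tk+s,&\sigma&=s+v_Nk/N.\end{aligned}\tag{9}$$
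Because $\varphi(x)\varphi(y)-\varphi(X)^2=O(r^2)$ and $\|r^2v_N\|_2=O(N^{-1/2})$, the kernel $\rho$ is admissible. Its $L^2$ limit is $\rho_\infty=(-\Delta_x-\Delta_y)k_\infty+\Pi\,\delta^3(r)$. Since $\|k\|_2\le C\sqrt\ell$, we can fix $\ell$ such that $\|k\|_2\le1/6$.

We also need the operators
$$\begin{aligned}B(j)&=\iint\bar j\,a_xa_y,&A&=a_xa_y-k(x,y),\\ d&=\varphi(x)a_y+\varphi(y)a_x,&I&=v_Nd+2w_Nb_X,\\ \Gamma&=I+N^{-1/2}v_NA.\end{aligned}\tag{10}$$
The last four depend symmetrically on $x$ and $y$. The operator $A$ measures the deviation of a pair from its ladder amplitude.

Let $\mathcal W$ be the Weyl operator that shifts $a_x$ by $\sqrt N\varphi(x)$ and $b_x$ by $\sqrt N\psi(x)$. Let $\Omega$ be $\mathcal W^*\Psi$ up to a phase, and write $\langle O\rangle=\langle\Omega,O\Omega\rangle$. We insert the shifts in (1), use (5), and write $a_xa_y=A+k$ in the cubic terms. For a suitable phase this gives $i\partial_t\Omega=G\Omega$ with
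$$G=G_0+N^{-1/2}\,\mathrm{Re}\iint I^*A+Q,\tag{11}$$
where
$$\begin{aligned}G_0&=K+\frac1{2N}\iint v_N\,a_x^*a_y^*a_ya_x-\mathrm{Re}\,B(\mathsf Tk)+\tfrac12\langle k,\mathsf Tk\rangle,\\ Q&=(\delta+\nu)\mathcal N_{\rm m}+\iint\big(\tfrac12v_Nd^*d+2w_N\,\mathrm{Re}\,b_X^*d\big)+\mathrm{Re}\,B(\rho)+2\,\mathrm{Re}\big(a(p)+b(q)\big).\end{aligned}\tag{12}$$
The coefficients of the linear terms are
$$\begin{aligned}p(x)&=\sqrt N\Big[\int\sigma\,\bar\varphi(y)\,dy-\Pi(x)\bar\varphi(x)\Big],\\ q(X)&=\sqrt N\Big[\int w_N\big(\varphi(x)\varphi(y)+k/N\big)dr+\nu\psi(X)-g\varphi(X)^2\Big].\end{aligned}\tag{13}$$
Expand the smooth factors in powers of $r$. The zeroth order cancels by (4), and the first order vanishes by radial symmetry. Thus $p$, $q$ and their time derivatives are $O(N^{-3/2})$ in $L^2$.

The equations of motion follow from
$$\begin{aligned}[a_x,G]&=-\Delta a_x+R_x,\\ R_x&=p(x)+\int\Big[\sigma a_y^*+\big(\bar\varphi(y)+N^{-1/2}a_y^*\big)\Gamma\Big]dy,\\ [b_X,G]&=(-\tfrac12\Delta+\delta+\nu)b_X+q(X)+\int w_N\big(d+N^{-1/2}A\big)dr.\end{aligned}\tag{14}$$
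Using $[a_x,R_y]=\sigma+N^{-1/2}\Gamma$, we find for symmetric $j$ that
$$\begin{aligned}[B(j),G]&=Y(j)+Z(j),\\ Y(j)&=\iint\big(\overline{\mathsf Tj}\,A+N^{-1/2}\,\bar j\,I\big),\\ Z(j)&=\langle j,\rho\rangle+2\int R_x\,a(j_x)\,dx.\end{aligned}\tag{15}$$
For kernels of the form (6), the two terms of $Y$ can each be as large as $\sqrt N$. Equation (15) expresses their sum as a commutator plus a remainder. It replaces the ladder approximation in what follows.

## 4. Fluctuation energy and depletion

We put $c_x=a_x-a^*(k_x)$. Completing the squares in (12) gives
$$\begin{aligned}G_0&=\mathcal K+\mathcal V-\int a^*(\nabla_xk_x)\,a(\nabla_xk_x)\,dx,\\ \mathcal K&=\int\big(\nabla c_x^*\nabla c_x+\tfrac12\nabla b_x^*\nabla b_x\big),\qquad\mathcal V=\frac1{2N}\iint v_NA^*A.\end{aligned}\tag{16}$$
The last term of $G_0$ is bounded by $C\mathcal N$. We measure vectors in the norm
$$\|\Xi\|_1^2=\langle\Xi,(\mathcal K+\mathcal V+\mathcal N+1)\Xi\rangle.$$

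It suffices to prove estimates for vectors with $\mathcal N\le C_1N$, where $C_1$ is a large constant. Indeed, the exponential series gives $\|e^{\mathcal N}\mathcal W^*e^{-2\mathcal N}\|\le e^{CN}$, and $\mathcal WK\mathcal W^*-K$ is linear in the fields up to a constant. Hence (2) implies $\|e^{\mathcal N}K^l\Omega\|\le e^{CN}$. All operators used below are polynomials of bounded degree in $K$ and the fields, with kernels whose Sobolev norms grow at most like a power of $N$. The components with $\mathcal N>C_1N$ therefore contribute $O(e^{-N})$ to each matrix element, and we omit them.

Most error terms belong to a single class, which we now define. A *field* $F_x$ is one of $a_x$, $b_x$, $a(j_x)$ or $a^*(j_x)$ with $j$ admissible, or a function of $x$ that is bounded in $L^2$ with each of its time derivatives. Every field obeys $\int\|F_x\Xi\|^2dx\le C\|(\mathcal N+1)^{1/2}\Xi\|^2$.

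An operator is *regular* if it is a finite linear combination of the identity, of terms $\int F_x^*\tilde F_x\,dx$, and of terms
$$\iint\zeta(x,y)\,E^*\,O_1\cdots O_n\,\tilde E,\qquad n\ge0.\tag{17}$$
The coefficients and each of their time derivatives must be bounded uniformly in $N$, and the factors in (17) must be of the following kind.

- Each of $E,\tilde E$ is either a field at $x$, $y$ or $X$, or the operator $N^{-1/2}A$.
- Each $O_i$ is $N^{-1/2}a(j_x)$, $N^{-1/2}a(j_y)$ or the adjoint of one of these, with $j$ admissible.
- The function $\zeta$ and each of its time derivatives are bounded by $C(v_N+|w_N|)$, and by $Cv_N$ if $A$ occurs.

The $O_i$ are uniformly bounded for $\mathcal N\le CN$. By the Cauchy-Schwarz inequality, every regular operator $O$ thus satisfies
$$|\langle\Xi,O\tilde\Xi\rangle|\le C\|\Xi\|_1\|\tilde\Xi\|_1.\tag{18}$$
For admissible $j$, the operator $B(j)=\int a(j_x)a_x\,dx$ is regular. So is $Z(j)$, because $a(j_x)$ commutes with $\Gamma$. The operator $Q$ is regular too, and obeys $\pm Q\le C(\mathcal N+1)$.

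We next bound the cubic term of (11). Its part containing $v_N$ has expectation value at most $C\|\mathcal N^{1/2}\Xi\|\,\|\mathcal V^{1/2}\Xi\|$. Its conversion part need not be controlled by $\mathcal V$, since we allow even $V=0$. There we insert
$$A=a_yc_x+a^*(k_x)a_y.$$
The second term contributes at most $C\mathcal N$. The first contributes at most
$$2N^{-1/2}\|\mathcal K^{1/2}\Xi\|\,\|(-\Delta_x)^{-1/2}\Theta\|,\qquad\Theta_x=\int w_N\,a_y^*b_X\Xi\,dy.$$

We write the square of the last norm with the Coulomb kernel and normal order the atomic operators. In the contracted term we use $\sup_x\int|w_N(r)|\,|x-r|^{-1}dr\le CN$. In the other term we use the Cauchy-Schwarz inequality and Newton's theorem for the radial function $|w_N|$. The result is
$$\|(-\Delta_x)^{-1/2}\Theta\|^2\le CN\|\mathcal N^{1/2}\Xi\|^2+C\int\frac{\|a_yb_X\Xi\|^2}{|X-y|}\,dX\,dy.$$
Now $|X-y|^{-1}\le-\epsilon\Delta_X+1/4\epsilon$ and $\int a_y^*a_y\le C_1N$. For $\epsilon\le1$, the right-hand side is thus at most $CN\langle\Xi,(\epsilon\mathcal K+\epsilon^{-1}\mathcal N)\Xi\rangle$. Choosing $\epsilon$ small, we find that the whole cubic term is bounded in absolute value by $\frac12(\mathcal K+\mathcal V)+C(\mathcal N+1)$.

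We now introduce
$$P=\mathrm{Im}\,B(\partial_tk),\qquad M=\mathcal N+1-2\,\mathrm{Re}\,B(k),\qquad\mathcal G=G-P+\lambda M.\tag{19}$$
Our choice of $\ell$ gives $\|2\,\mathrm{Re}\,B(k)\Xi\|\le\frac12\|(\mathcal N+1)\Xi\|$. Hence $M\ge\frac12(\mathcal N+1)$ and $\|(\mathcal N+1)\Xi\|\le2\|M\Xi\|$. For a large fixed $\lambda$ we conclude that
$$c\|\Xi\|_1^2\le\langle\Xi,\mathcal G\Xi\rangle\le C\|\Xi\|_1^2.\tag{20}$$

The corrections in (19) are chosen to cancel the large terms in the time derivative. Write $DO=\partial_tO+i[G,O]$, so that $d\langle O\rangle/dt=\langle DO\rangle$. Let $\partial$ denote either $\partial_t$ or the derivative at $\alpha=0$ under a phase rotation. This rotation multiplies $\varphi,p$ by $e^{i\alpha}$ and $\psi,k,\rho,q$ by $e^{2i\alpha}$, so that $\partial G=i[\mathcal N,G]$ and $\partial k=2ik$.

In both cases (12) gives $\partial G_0=-\mathrm{Re}\iint\overline{\mathsf T\partial k}\,A$. In the cubic term we have $\partial A=-\partial k$, while $\partial I=v_N\partial d$ produces a regular operator. Therefore, by (15),
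$$\partial G=-\mathrm{Re}\,Y(\partial k)+\text{regular}=i[G,\mathrm{Im}\,B(\partial k)]+\text{regular}.\tag{21}$$
The two cases of (21) state that $D(G-P)$ and $DM$ are regular. Thus $D\mathcal G$ is regular.

To reach higher moments we define
$$O'=DO-i[\mathcal G,O]=\partial_tO+i[P-\lambda M,O].$$
This operation obeys the Leibniz rule and commutes with taking adjoints. With $\tilde k=\partial_tk-2i\lambda k$ it acts as
$$\begin{aligned}a_x'&=i\lambda a_x+a^*(\tilde k_x),\qquad b_x'=2i\lambda b_x,\\ A'&=2i\lambda A+a^*(\tilde k_x)a_y+a^*(\tilde k_y)a_x.\end{aligned}\tag{22}$$
The large kernel $\partial_tk(x,y)$ has cancelled from $A'$. Compositions of admissible kernels are admissible, so (22) shows that $O'$ is regular whenever $O$ is. In particular, $\mathcal G'=D\mathcal G$ and $\mathcal G''$ both satisfy (18).

We have
$$D(\mathcal G^3)=3\mathcal G\mathcal G'\mathcal G+[\mathcal G,[\mathcal G,\mathcal G']],\qquad D\big(i[\mathcal G,\mathcal G']\big)=i[\mathcal G,\mathcal G'']-[\mathcal G,[\mathcal G,\mathcal G']].$$
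The double commutators cancel in the sum, and so
$$\frac d{dt}\langle\mathcal G\rangle=\langle\mathcal G'\rangle,\qquad\frac d{dt}\big\langle\mathcal G^3+i[\mathcal G,\mathcal G']\big\rangle=\big\langle3\mathcal G\mathcal G'\mathcal G+i[\mathcal G,\mathcal G'']\big\rangle.\tag{23}$$

At $t=0$ we have $\Omega=|0\rangle$ and $\mathcal G\Omega=\lambda\Omega$. By (18), (20) and Gronwall's lemma, the first identity bounds $\|\Omega\|_1$. In the second identity, $\langle\mathcal G^3\rangle$ is comparable to $\|\mathcal G\Omega\|_1^2$, and $|\langle\mathcal G\mathcal G'\mathcal G\rangle|\le C\|\mathcal G\Omega\|_1^2$. Both commutators are bounded by $C\|\mathcal G\Omega\|_1\|\Omega\|_1$. A second use of Gronwall's lemma yields
$$\|\Omega\|_1+\|\mathcal G\Omega\|_1\le C.\tag{24}$$

This has three consequences. First, suppose that $O$ and $DO$ are regular. Then $i[\mathcal G,O]=DO-O'$ is regular, and
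$$c\|O\Omega\|_1^2\le\langle O\Omega,O\mathcal G\Omega\rangle+\langle O\Omega,[\mathcal G,O]\Omega\rangle\le C\|O\Omega\|_1.$$
Hence
$$\|O\Omega\|_1\le C.\tag{25}$$
By (14), this applies to $a(e)$ and $a^*(e)$ for fixed $e\in H^\infty$.

Second, (25) applies to $M$. The number of atoms outside the two condensates therefore obeys
$$\langle\mathcal N^2\rangle\le C.\tag{26}$$

Third, for symmetric admissible $j$,
$$\|B(j)\Omega\|_1\le C.\tag{27}$$
To prove this, let $E$ be any of the families $\nabla c_x$, $\nabla b_x$, $a_x$, $b_x$ and $(v_N/N)^{1/2}A$ that make up the norm. Only $\nabla c_x$ fails to commute with $B(j)$. The commutators that we need follow from
$$\begin{aligned}[c_x,B(j)]&=2\int k(x,y)a(j_y)\,dy,&[c_x,M]&=c_x-2\int k(x,y)a(k_y)\,dy,\\ [a_x,M]&=a_x-2a^*(k_x),&[b_x,M]&=2b_x,\end{aligned}$$
and $[A,M]=2A-2a^*(k_x)a_y-2a^*(k_y)a_x$. Thus $[E,B(j)]\Omega$ and $[E,M]\Omega$ are bounded by $C\|\Omega\|_1$ in the $L^2$ norm over the position labels. In that norm,
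$$\|EB(j)\Omega\|\le C\|ME\Omega\|+C\le C\|M\Omega\|_1+C,$$
which together with (26) gives (27).

## 5. Pair correlations and molecular self energy

The linearization of (5) is $i\partial_tu=\mathcal Lu$, where $u=(u_{\rm a},u_{\rm m})$ and
$$\mathcal Lu=\begin{pmatrix}-\Delta u_{\rm a}+\Pi\bar u_{\rm a}+\bar\varphi\,(16\pi\mathfrak a\varphi u_{\rm a}+2gu_{\rm m})\\(-\frac12\Delta+\delta)u_{\rm m}+2g\varphi u_{\rm a}\end{pmatrix}.\tag{28}$$
It is well posed in every $H^s$, in both directions of time. The real-linear operator $\mathcal L$ is symmetric for $\mathrm{Re}\langle\cdot,\cdot\rangle$, so the flow preserves $\mathrm{Im}\langle\cdot,\cdot\rangle$. For a solution $u$ in $H^\infty$ we put
$$\Phi(u)=\mathrm{Im}\big(a(u_{\rm a})+b(u_{\rm m})\big),\qquad\tilde\Phi(u)=\Phi(u)-N^{-1/2}\,\mathrm{Im}\,B(j),\qquad j=\kappa[u_{\rm a}\varphi,\tfrac12u_{\rm m}].$$

We compute $D\tilde\Phi$ from (14) and (15). By (7), the terms with $v_NA$ and $w_NA$ that carry no further field operator cancel. What is left of them is $N^{-1/2}A$ integrated against
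$$v_N\big[\tfrac12u_{\rm a}(x)\varphi(y)+\tfrac12u_{\rm a}(y)\varphi(x)-u_{\rm a}(X)\varphi(X)\big].$$
The bracket is $O(r^2)$, so this kernel is $N^{-1/2}$ times an admissible one.

For the terms linear in the fields we use two consequences of (4):
$$\int\big(1-\omega(Nr)\big)I\,dr\simeq\Pi^{(1)}_X,\qquad\int\big(w_Nd-\tfrac12h(Nr)I\big)dr+\nu b_X\simeq2g\varphi(X)a_X.$$
Here $\Pi^{(1)}_x=16\pi\mathfrak a\varphi(x)a_x+2gb_x$. The sign $\simeq$ means equality after integration against a smooth function, up to a linear term whose coefficient is $O(1/N)$ in $L^2$. In the same sense $\int\sigma a_y^*\,dy\simeq\Pi(x)a_x^*$.

The linear terms thus combine into $\mathcal L$, and they cancel against $\partial_tu$ by the symmetry of $\mathcal L$. With $\tau$ the remainder (7) belonging to $j$, we are left with
$$\sqrt N\,D\tilde\Phi=-\mathrm{Im}\,B(\partial_tj)+\mathrm{Re}\Big[\iint\bar\tau A+Z(j)-\iint\bar u_{\rm a}(x)\,a_y^*\,\Gamma\Big]+N^{-1/2}\,(\text{regular}).\tag{29}$$

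The right-hand side is regular, so $\|\tilde\Phi\Omega\|_1\le C$ by (25). For two solutions $u$ and $\tilde u$, the time derivative of $\langle\tilde\Phi(u)\tilde\Phi(\tilde u)\rangle$ is then $O(N^{-1/2})$. Together with (26) this gives
$$\langle\Phi(u(t))\,\Phi(\tilde u(t))\rangle=\langle\Phi(u(0))\,\Phi(\tilde u(0))\rangle_0+O(N^{-1/2}),\tag{30}$$
where $\langle\cdot\rangle_0$ is the vacuum expectation value.

Let $\hat a,\hat b$ be the Bogoliubov fields. They solve $i\partial_t(\hat a,\hat b)=\mathcal L(\hat a,\hat b)$, with complex conjugation read as the adjoint, and they equal $(a,b)$ at $t=0$. They obey the canonical commutation relations and do not depend on $N$.

Since $u(t)$ and $\tilde u(t)$ in (30) are arbitrary, all smeared two-point functions of $\Omega$ converge to those of $\hat a,\hat b$ in the vacuum. By (26), the normal-ordered ones converge weakly in $L^2(\mathbb R^6)$. By Fatou's lemma, $\hat a_x|0\rangle$ and $\hat b_x|0\rangle$ are square integrable in $x$, uniformly in time. We can thus define
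$$n(x)=\langle\hat a_x^*\hat a_x\rangle_0,\qquad\mu(x)=\langle\hat a_x^*\hat b_x\rangle_0,\qquad m(x,y)=\langle\hat a_x\hat a_y\rangle_0,$$
with $n,\mu\in L^1(\mathbb R^3)$ and $m\in L^2(\mathbb R^6)$.

Two-point functions alone do not determine the limit of (29), because $\Gamma$ contains $N^{-1/2}v_NA$. The resulting three-point correlations are not negligible. We now show that they replace the bare couplings by the dressed ones.

The vectors $\gamma_x=\int\Gamma\Omega\,dy$ satisfy $\int\|\gamma_x\|^2dx\le C\|\Omega\|_1^2$. For $e\in C_c^\infty$ and $j_e=\kappa[e,0]$, equations (7) and (15) and the first relation $\simeq$ above give
$$\iint\bar e(x)\,\Gamma=\int\bar e(x)\,\Pi_x^{(1)}dx+N^{-1/2}\big([B(j_e),\mathcal G]+\text{regular}\big).\tag{31}$$
Here we used that $[B(j_e),G-\mathcal G]$ is regular. By (20), (24) and (27), the matrix element of the last bracket between $\Xi$ and $\Omega$ is at most $C\|\Xi\|_1$. We take $\Xi=a(\tilde e)\Omega$ or $\Xi=a^*(\tilde e)\Omega$ with $\tilde e\in C_c^\infty$, and use (25) and (30). This shows that
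$$\int\langle F_x\Omega,\gamma_x\rangle\,dx\longrightarrow\int\langle\hat F_x^*\,\hat\Pi_x^{(1)}\rangle_0\,dx\tag{32}$$
for $F_x=e(x)a(\tilde e)$ and $F_x=e(x)a^*(\tilde e)$. A hat means that $a,b$ are replaced by $\hat a,\hat b$.

For $F_x=a(j_x)$ or $a^*(j_x)$, both sides of (32) are bounded by $C\|j\|_2$. By density, (32) extends to all kernels $j$ that converge in $L^2$, with the limiting kernel on the right.

It also extends to $F_x=u_{\rm a}(x)a_x$. Indeed, $a_x=c_x+a^*(k_x)$, where $c_x\Omega$ is bounded in $H^1$ and $k$ converges in $L^2$. Mollifying $a_x\Omega$ in $x$ therefore causes an $L^2$ error that is small uniformly in $N$. After mollification, $F_x$ has the form $a(j_x)$ with a fixed $j\in L^2$. On the right-hand side the mollifier can be removed because $\hat a_x|0\rangle$ is square integrable.

We can now take the limit of the expectation value of each term in (29). Moving a smooth factor in front of $\Gamma$ between $x$ and $y$ costs $O(1/N)$. By (32), the last term in the square brackets tends to $\langle u_{\rm a},16\pi\mathfrak a\varphi n+2g\mu\rangle$.

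In $Z(j)$, the term with $p$ tends to zero. The term with $N^{-1/2}a_y^*$ is bounded by $CN^{-1/2}\|(\mathcal N+1)\Omega\|\,\|\Omega\|_1$, and tends to zero by (26). The term with $\sigma$ converges because the integral operator $\sigma$ tends strongly to multiplication by $\Pi$. The term with $\bar\varphi\,\Gamma$ is covered by (32). Hence $\langle Z(j)\rangle\to\langle j_\infty,\rho_\infty+J\rangle$, where
$$J(x,y)=\big\langle\big(\Pi(x)\hat a_x^*+\bar\varphi(x)\hat\Pi_x^{(1)}\big)\hat a_y\big\rangle_0+(x\leftrightarrow y).$$
All these terms are bounded uniformly in time. Integrating (29) and using dominated convergence, we obtain
$$\begin{aligned}\lim_{N\to\infty}\sqrt N\langle\Phi(u(t))\rangle={}&\mathrm{Im}\langle j_\infty,m\rangle(t)-\int_0^t\mathrm{Im}\langle\partial_tj_\infty,m\rangle\,dt'\\&+\int_0^t\mathrm{Re}\big[\langle\tau_\infty,m-k_\infty\rangle+\langle j_\infty,\rho_\infty+J\rangle-\langle u_{\rm a},16\pi\mathfrak a\varphi n+2g\mu\rangle\big]dt'.\end{aligned}\tag{33}$$

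It remains to remove the auxiliary cutoff $\chi$ from this expression. The Bogoliubov equations give
$$i\partial_tm=(-\Delta_x-\Delta_y)m+\Pi\,\delta^3(r)+J=(-\Delta_x-\Delta_y)(m-k_\infty)+\rho_\infty+J.\tag{34}$$
Together with the other normal-ordered two-point functions, $m$ solves a closed linear system in $L^2$. Its generator is a constant-coefficient self-adjoint operator plus a bounded operator that is smooth in time. Its only inhomogeneous term is $\Pi\,\delta^3(r)$.

After we subtract $k_\infty$ from $m$, the inhomogeneous term is smooth in time with values in $L^2$, and vanishes for $t\le0$. Differentiating Duhamel's formula shows that the solution, and thus $J$, has the same properties. Then (34) implies $m-k_\infty\in C^\infty(\mathbb R;H^2(\mathbb R^6))$. Its trace at $r=0$ is the regularized anomalous density
$$m_{\rm reg}(X)=\lim_{r\to0}\Big[m(x,y)+\frac{\Pi(X)}{8\pi|r|}\Big],\tag{35}$$
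where the limit exists in $L^2(dX)$.

We pair (34) with $j_\infty$ and use (8) with $\vartheta=8\pi\mathfrak a u_{\rm a}\varphi+gu_{\rm m}$. This gives
$$\frac d{dt}\mathrm{Im}\langle j_\infty,m\rangle=\mathrm{Im}\langle\partial_tj_\infty,m\rangle-\mathrm{Re}\big[\langle\vartheta,m_{\rm reg}\rangle+\langle\tau_\infty,m-k_\infty\rangle+\langle j_\infty,\rho_\infty+J\rangle\big].$$
Equation (33) therefore reduces to
$$\lim_{N\to\infty}\sqrt N\langle\Phi(u(t))\rangle=-\int_0^t\mathrm{Re}\big[\langle\vartheta,m_{\rm reg}\rangle+\langle u_{\rm a},16\pi\mathfrak a\varphi n+2g\mu\rangle\big]dt'.\tag{36}$$

The molecular self energy is contained in $m_{\rm reg}$. To exhibit it, we split $m$ into the parts driven by $\Pi\,\delta^3(r)$ and by $J$ in (34). By causality we may cut off $\Pi$ smoothly after $t_{\rm f}$. We transform the first part to total momentum $\mathbf P$ and to a frequency $\varpi$ in the upper half plane. With $\varepsilon=\varpi-\mathbf P^2/2$, it equals $-\Pi\,e^{i\sqrt{\varepsilon/2}\,|r|}/8\pi|r|$. Expanding at $r=0$ gives
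$$\begin{aligned}m_{\rm reg}&=-\frac i{8\sqrt2\,\pi}\sqrt{i\partial_t+\tfrac12\Delta}\;\Pi+m_{\rm med},\\ m_{\rm med}(t)&=-i\Big[\int_0^te^{i(t-t')(\Delta_x+\Delta_y)}J(t')\,dt'\Big]_{x=y}.\end{aligned}\tag{37}$$
The integral lies in $H^2$ because $J$ is smooth in time, so its trace exists. In the time domain the square root is
$$\Big(\sqrt{i\partial_t+\tfrac12\Delta}\;\Pi\Big)(t)=e^{i\pi/4}\int_0^t\frac{e^{i(t-t')\Delta/2}}{\sqrt{\pi(t-t')}}\big(\partial_{t'}-\tfrac i2\Delta\big)\Pi(t')\,dt'.\tag{38}$$
This kernel does not involve the detuning, so it applies unchanged when the detuning varies.

## 6. Mean-field theory and its first correction

If $i\partial_tz=\mathcal Lz+f$, then $\frac d{dt}\mathrm{Im}\langle u,z\rangle=-\mathrm{Re}\langle u,f\rangle$. We compare this with (36), in which $u(t)$ is arbitrary, and arrive at our main result.

*Let $V$, $W$, $\delta$ and $\eta$ be as in section 2. Let $\Psi$ be the exact evolution generated by (1), and let $(\varphi,\psi)$ solve (5) with the couplings (4). On every bounded time interval the depletion obeys (26). At every fixed time, as $N\to\infty$,*
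$$\frac{\langle\Psi,a_x\Psi\rangle}{\sqrt N}=\varphi+\frac{z_{\rm a}}N+o\Big(\frac1N\Big),\qquad\frac{\langle\Psi,b_x\Psi\rangle}{\sqrt N}=\psi+\frac{z_{\rm m}}N+o\Big(\frac1N\Big),\tag{39}$$
*after integration against any function in $H^\infty$. Here $z=(z_{\rm a},z_{\rm m})$ is the unique solution in $C(\mathbb R;H^{-2})$ of*
$$i\partial_tz=\mathcal Lz+\begin{pmatrix}8\pi\mathfrak a\,(2n\varphi+m_{\rm reg}\bar\varphi)+2g\mu\\ g\,m_{\rm reg}\end{pmatrix},\qquad z(0)=0,\tag{40}$$
*and $m_{\rm reg}$ is given by (37).*

Through order $1/N$, the potentials thus enter only through $\mathfrak a$, $g$ and the position of the resonance. The structure of (40) is the one suggested by a formal expansion with contact interactions, as in the work of Castin and Dum on a single condensate [22] and in the Hartree-Fock-Bogoliubov theories [8,9]. What is new is that it gives the exact asymptotics of (1). A Gaussian ansatz applied directly to (1) would put the bare integrals $\int V$ and $\int W$ in front of $n$ and $\mu$. The three-point correlations in (31) change these into $8\pi\mathfrak a$ and $g$.

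We now compare with the equations of Duine and Stoof. In our units their coupling is $g/\sqrt N$. At leading order their equations agree with (5). At order $1/N$ they give (40) with the inhomogeneous term replaced by
$$\Big(0,\ -\frac{ig^2}{4\sqrt2\,\pi}\sqrt{i\partial_t+\tfrac12\Delta}\;\psi\Big).\tag{41}$$
This is exactly what the part $2g\psi$ of $\Pi$ contributes to $g\,m_{\rm reg}$ through the first term of (37). Their self energy, with its coefficient and its galilean invariant form, therefore follows from the exact dynamics.

Equation (40) contains two further kinds of terms of the same order. First, the square root acts on the whole pairing field $8\pi\mathfrak a\varphi^2+2g\psi$, and it also enters the atomic equation. Second, the noncondensed particles contribute through $n$, $\mu$ and $m_{\rm med}$.

The terms of the second kind survive even without background scattering. Let $V=0$ and $g\ne0$, so that the atomic inhomogeneous term is $2g\mu$. Suppose that $\mu$ vanishes on $[0,t_{\rm f}]$. The equation for $\hat b$ gives
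$$\frac d{dt}\int\|\hat b_x|0\rangle\|^2dx=4g\,\mathrm{Im}\int\varphi\bar\mu=0,$$
so that $\hat b_x|0\rangle=0$. The same equation then forces $\hat a_x|0\rangle=0$ on the open set of space-time where $\varphi\ne0$. On that set the equation for $\hat a$ reduces to $\psi\,\hat a_x^*|0\rangle=0$. The commutation relations give $\|\hat a^*(e)|0\rangle\|\ge\|e\|_2$, and hence $\psi=0$ there.

Consequently, $\mu$ is not identically zero if the two condensates overlap at some time in $[0,t_{\rm f}]$. In that case $z$ differs both from zero and from the correction generated by (41). The error $1/N$ of the mean-field equations (5) is therefore sharp, and adding only the two-body self energy does not reduce its order.

## 7. Conclusions and outlook

We have derived the coupled equations for atomic and molecular condensates from the bare atom-molecule hamiltonian, together with their complete first correction in the gas parameter. The result holds for inhomogeneous condensates, for any molecular fraction, and for any smooth sweep of the detuning, including sweeps through the resonance. It confirms the dressed couplings and the nonlocal self energy of [5], and it identifies the terms that must accompany them.

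In our limit the width of the resonance is comparable to the mean-field energy. This is the regime of narrow resonances, and it does not include the broad resonance of [1]. We have also assumed a nonnegative background potential and a gas loaded by coherent sources. As in [5], elastic collisions that involve molecules are not part of the hamiltonian. Including these collisions, treating broad resonances, and finding a rate for the remainder in (39) are left open.

## References

[1] Donley E A, Claussen N R, Thompson S T and Wieman C E 2002 *Nature* **417** 529

[2] Zhang Z, Nagata S, Yao K-X and Chin C 2023 *Nat. Phys.* **19** 1466

[3] Drummond P D, Kheruntsyan K V and He H 1998 *Phys. Rev. Lett.* **81** 3055

[4] Timmermans E, Tommasini P, Hussein M and Kerman A 1999 *Phys. Rep.* **315** 199

[5] Duine R A and Stoof H T C 2003 Microscopic many-body theory of atomic Bose gases near a Feshbach resonance *J. Opt. B* **5** S212

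[6] Duine R A and Stoof H T C 2003 Many-body aspects of coherent atom-molecule oscillations, arXiv:cond-mat/0302304

[7] Duine R A and Stoof H T C 2004 *Phys. Rep.* **396** 115

[8] Holland M, Park J and Walser R 2001 *Phys. Rev. Lett.* **86** 1915

[9] Kokkelmans S J J M F and Holland M J 2002 *Phys. Rev. Lett.* **89** 180401

[10] Wang Z, Wang K, Zhang Z, Nagata S, Chin C and Levin K 2023 arXiv:2310.01639

[11] Köhler T, Gasenzer T and Burnett K 2003 *Phys. Rev. A* **67** 013601

[12] Erdős L, Schlein B and Yau H-T 2010 *Ann. Math.* **172** 291

[13] Pickl P 2015 *Rev. Math. Phys.* **27** 1550003

[14] Benedikter N, de Oliveira G and Schlein B 2015 *Commun. Pure Appl. Math.* **68** 1399

[15] Brennecke C and Schlein B 2019 *Anal. PDE* **12** 1513

[16] Caraci C, Oldenburg J and Schlein B 2023 arXiv:2308.11687

[17] Chueng M, Zhu K and Wang H 2026 arXiv:2610.06367

[18] Boßmann L, Petrat S, Pickl P and Soffer A 2019 arXiv:1912.11004

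[19] Brennecke C and Kroschinsky W 2025 Derivation of the Gross-Pitaevskii dynamics through renormalized excitation number operators *Forum Math. Sigma* **13**

[20] Kisyński J 1964 *Studia Math.* **23** 285

[21] Cazenave T 2003 *Semilinear Schrödinger Equations* (Providence, RI: American Mathematical Society)

[22] Castin Y and Dum R 1998 *Phys. Rev. A* **57** 3008
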